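\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\FF}{\mathbb F}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}\newcommand{\ee}{\mathbf e}\newcommand{\nn}{\mathbf n}
\newcommand{\tG}{\widetilde G}\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\wt}{wt}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Counting solvable extensions of function fields by multi-invariants}
\author{Claude}
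\date{Autonomous unpublished manuscript}
\begin{abstract}
For every global function field $K$ and every finite solvable group $G$ of order
prime to the characteristic, we prove an asymptotic formula for the number of
$G$-extensions of $K$ whose multi-invariants have given degrees, uniformly when
these degrees are comparable. There is no condition on the size of the constant
field. Finitely many local conditions may be imposed, and the leading constant
has the form predicted by Loughran and Santens.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Malle's conjecture \cite{Mal} predicts how many extensions of a number field have
a given Galois group $G$ and bounded discriminant. The discriminant mixes together
primes that ramify in different ways. Gundlach \cite{Gun} separated them by
attaching to each tame ramification type $c$ the product $\inv_c$ of the norms of
the primes of that type. A closely related question was asked by Ellenberg and
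Venkatesh \cite{EV}, who arrived at it through function fields.

\begin{conjecture}[{\cite[Conjecture 1.5]{Gun}}]\label{conj}
Let $0<\lambda<1$. As all $X_c$ tend to infinity, the number of $G$-extensions with
$\lambda X_c<\inv_c\le X_c$ for every $c$ is asymptotic to a constant multiple of
$\prod_cX_c$.
\end{conjecture}

Gundlach proved this for abelian groups, and Shankar and Thorne \cite{ST} proved a
version for $S_3$. Over $\QQ$, Hansen and Zanoli \cite{HZ} treated $D_4$ when no
$X_c$ is very small compared with the others, and Hansen \cite{Han} treated $Q_8$.
Loughran and Santens \cite{LS1}, \cite[\S9]{LS2} predict the leading constant in
terms of the Brauer group of $BG$.

Over a function field with constant field $\FF_q$, the topology of Hurwitz spaces
gives results for all tame groups, provided that $q$ is large in terms of $G$.
Ellenberg, Tran and Westerland \cite{ETW} obtained upper bounds in this way, and
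the work of Landesman and Levy \cite{LL} and of Santens has led to asymptotic
formulas with the predicted constant; see \cite[\S1.2]{LS2}. Harmonic analysis
needs no condition on $q$ and handles abelian groups; see \cite{He}. We treat all
tame solvable groups for every $q$. Thus a single field, such as $\FF_2(x)$, is
allowed together with every group of odd order.

Let $K$ be a function field with constant field $\FF_q$ and absolute Galois group
$\Gamma$, and let $G\ne1$ have order prime to $q$. A \emph{type} $c$ is an orbit of
$g\mapsto g^q$ on the non-trivial conjugacy classes of $G$. Let $r_c$ be its length.
Every place ramified in $\varphi\colon\Gamma\to G$ has a type, and we write
$\inv_c(\varphi)=q^{n_c(\varphi)}$. For each place $v$, choose a non-empty,
conjugation-stable set $\Sigma_v\subseteq\Hom(\Gamma_v,G)$, equal to the whole set
for almost all $v$. For $\nn=(n_c)$ put $n=\sum_cn_c$ and
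\[
N(\nn)=\#\{\varphi\colon\Gamma\to G:\ n_c(\varphi)=n_c\text{ for all }c,\
\varphi|_{\Gamma_v}\in\Sigma_v\text{ for all }v\}.
\]
If all $n_c$ are positive, the image of the geometric Galois group meets every
conjugacy class and so equals $G$. We are then counting regular Galois extensions
together with an isomorphism of their Galois group with $G$.

Let $K_c=K\FF_{q^{r_c}}$, let $h_c$ be its class number, and let $g_K$ be the genus
of $K$. Put $H_v(\varphi)=q_v$ if $\varphi$ is ramified at $v$, and $H_v(\varphi)=1$
otherwise. With $w$ running over places of $K_c$, define
\[
\tau=\prod_c\frac{h_c\,q^{r_c(1-g_K)}}{q^{r_c}-1}\ \prod_v\Bigg(\frac1{|G|}
\sum_{\varphi\in\Sigma_v}\frac1{H_v(\varphi)}\ \prod_c\prod_{w\mid v}
\Big(1-\frac1{q_w}\Big)\Bigg).
\]
The product converges absolutely and is positive. Finally, let $B_0(G)$ be the
Bogomolov multiplier, the group of classes in $H^2(G,\QQ/\ZZ)$ that vanish on every
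abelian subgroup.

\begin{theorem}\label{main}
Let $K$ be a global function field with constant field $\FF_q$, let $G\neq1$ be a
solvable group of order prime to $q$, and let $\delta>0$. There is a subgroup
$\Lambda$ of finite index in $\bigoplus_c\ZZ$, depending only on $G$ and $q$ and given
by \eqref{Lambda}, such that $N(\nn)=0$ for $\nn\notin\Lambda$ and
\[
N(\nn)\sim|G|\cdot|B_0(G)[q-1]|\cdot\tau\cdot q^{n}\qquad(n\to\infty),
\]
uniformly for $\nn\in\Lambda$ with $\min_cn_c\ge\delta n$.
\end{theorem}

\begin{remark}
In the notation of Conjecture \ref{conj}, the theorem covers $X_c=X^{a_c}$ for all
positive exponents $a_c$. It does not cover more lopsided regions, and it does not
apply to number fields. As $\delta\to0$, the permitted $\nn$ account for almost all
positive $\nn\in\Lambda$ with a given sum. We therefore also obtain the expected
lower bound, with its leading constant, when extensions are ordered by the product
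of the ramified primes.
\end{remark}

We remove one chief factor of $G$ at a time by Poisson summation in Galois
cohomology, a method developed by Frei, Loughran and Newton \cite{FLN} and by Alberts
and O'Dorney \cite{AO}; see \cite{ALWW,KP} for related inductions. There are two
difficulties.

First, the terms that survive are not ordinary counts for the quotient group. They
are weighted by obstructions to lifting, such as R\'edei symbols. We therefore run the
induction on counts twisted by a $3$-cocycle. These are the arithmetic
Dijkgraaf--Witten sums of \cite{Kim,HKM}, and our Poisson formula is a form, with
local weights, of the duality studied by Eichler \cite{Eic}. Twists to which it does
not apply are shown to cancel by bilinear and trilinear estimates, in the spirit of
\cite{FI} and \cite{KS}.

Second, the number of error terms is governed by torsion in class groups. We need a
subexponential bound for it. Having no reference, we include a proof. It uses jet
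differentials with the weights of Green and Griffiths, and the harmonic sum exploited
by Demailly \cite{Dem}. Interpolation in derivatives is also familiar from list
decoding \cite{Kop}, and our zero estimate is the argument behind the multiplicity
Schwartz--Zippel lemma of \cite{DKSS}.

Section \ref{s2} defines the twisted counts and their expected values. Section
\ref{s3} describes lifts through a chief factor. Section \ref{s4} bounds class group
torsion, and Section \ref{s5} contains the remaining estimates. We prove Theorem
\ref{main} in Section \ref{s6} and discuss its constant in Section \ref{s7}.

\section{Multi-invariants and twisted counts}\label{s2}

All finite groups have order prime to $q$. Put $k=\overline{\FF}_q$,
$\Pi_d=\Gal(k/\FF_{q^d})$ and $\Pi=\Pi_1$. Let $\mu=k^\times$, written additively when it
is a coefficient module, and fix an injective character $\ee\colon\mu\to\mathbb C^\times$.
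We have $H^i(\Pi,\mu)=0$ for $i>0$. Write $\tG=G\times\Pi$. A homomorphism from a Galois
group to $G$ is also regarded as a homomorphism to $\tG$, using the action on $k$.
Cochains are continuous and normalised.

\subsection{Local invariants}
Let $T_d=(\varprojlim\mu_j(k))\rtimes\Pi_d$. It is generated by a fixed generator
$\iota$ of the first factor and the Frobenius $F$, with $F\iota F^{-1}=\iota^{q^d}$. A
\emph{marking} of a place $v$ of degree $d$ is a choice of a place of $K^{\rm sep}$ above
$v$ and of a Frobenius element in the tame quotient of its decomposition group. It
identifies that quotient with $T_d$. Markings carry a natural probability measure.
Wild inertia affects none of our homomorphisms or cohomology groups, so we use $T_d$
in place of $\Gamma_v$. The type of $\varphi$ at $v$ is that of $\varphi(\iota)$. There are
$r_c|G|$ homomorphisms $T_d\to G$ of type $c$ if $r_c\mid d$, and none otherwise.

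A class in $H^2(T_d,\mu)$ is an extension of $T_d$ by $\mu$. With tildes denoting
lifts, its invariant is
\begin{equation}\label{inv}
\inv=\tilde F\,\tilde\iota^{\,1/q^d}\tilde F^{-1}\tilde\iota^{-1}\in\mu .
\end{equation}
Under a fixed identification of $\mu$ with a subgroup of $\QQ/\ZZ$, this is the usual
invariant of a Brauer class. So the invariants of a class in $H^2(\Gamma,\mu)$ sum to
zero.

For a $2$-cocycle $\alpha$ and commuting elements $x,y$, let $[x,y]_\alpha\in\mu$ be the
commutator of their lifts. For abelian $N$ this identifies $H^2(N,\mu)$ with the
alternating forms on $N$. Let $\mathcal B\subseteq H^2(\tG,\mu)$ consist of the classes
with $[x,y]_\alpha=0$ for all commuting $x,y\in G$.

\begin{lemma}\label{local}
Let $\varphi\colon T_d\to G$ and $g=\varphi(\iota)$.
\begin{enumerate}
\item Let $\alpha\in H^2(G\times\Pi_d,\mu)$, and let $x\in G$ commute with $g$. Replacing
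$\varphi(F)$ by $x\varphi(F)$ adds $[x,g]_\alpha$ to $\inv\varphi^*\alpha$.
\item There are homomorphisms $\zeta_c\colon\mathcal B\to\mu$ such that
$\inv\varphi^*\alpha=(d/r_c)\zeta_c(\alpha)$ whenever $\alpha\in\mathcal B$ and $\varphi$ has
type $c$.
\item $|\mathcal B|=|H^1(\tG,\mu)|\cdot|B_0(G)[q-1]|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{inv}. For (2), let $E$ be the preimage of $G$ in the
extension defined by $\alpha$, and let $\phi$ lift the Frobenius of $\Pi$. The map
$\Phi(y)=\phi y^{1/q}\phi^{-1}$ permutes the conjugacy classes of $E$ and commutes with
multiplication by $\mu$. As $\alpha\in\mathcal B$, the classes above a given class of $G$
form a $\mu$-torsor. Hence $\Phi^{r_c}$ acts on all classes above $c$ as translation by one
element $\zeta_c(\alpha)$. By \eqref{inv}, the invariant is the translation given by $\Phi^d$.

For (3), put $\widehat G=\Hom(G,\mu)$ and use the exact sequence
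\[0\to H^1(\Pi,\widehat G)\to H^2(\tG,\mu)\to H^2(G,\mu)^\Pi\to0.\]
Frobenius acts on $H^2(G,\mu)$ as multiplication by $q$, and
$|H^1(\Pi,\widehat G)|=|\widehat G^{\,\Pi}|=|H^1(\tG,\mu)|$.
\end{proof}

Unramified classes have invariant zero. By reciprocity, $N(\nn)$ vanishes outside
\begin{equation}\label{Lambda}
\Lambda=\Big\{\nn:\ r_c\mid n_c\text{ for all }c,\quad
\sum_c\frac{n_c}{r_c}\zeta_c(\alpha)=0\text{ for all }\alpha\in\mathcal B\Big\}.
\end{equation}

\subsection{Twisted counts}
Let $\omega\in Z^3(\tG,\mu)$. A \emph{point} over $\Gamma$ or $T_d$ is a pair
$(\varphi,\theta)$, where $\varphi$ is a homomorphism to $G$ and $\theta$ is a $2$-cochain,
taken modulo coboundaries, with $d\theta=\varphi^*\omega$. Both groups have cohomological
dimension two, so $\theta$ always exists. If $\varphi\colon T_d\to G$ is unramified, there is
a unique unramified $\theta$.

\begin{definition}
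A \emph{weight} is a complex function $f$ on points over $T_d$ such that
$f(\varphi,\theta+b)=\ee(\inv b)f(\varphi,\theta)$ for every $2$-cocycle $b$. The
\emph{standard} weight vanishes when $\varphi$ is ramified and is $1$ on unramified points.

A \emph{datum of size $n$} is a finite list of places, of total degree $O(n)$, each with a
weight $f_v$ bounded by $O(1)$. Some places are fixed. The others are \emph{variable}: only
their degrees and weights are prescribed. They are chosen uniformly at random, subject to
all listed places being distinct. Unlisted places have the standard weight.
\end{definition}

For such a datum put
\begin{align*}
Z_G(\omega,f)&=\EE\ \frac1{|G|}\sum_{\varphi\colon\Gamma\to G}\ \prod_vf_v(\varphi|_v,\theta|_v),\\
B_G(\omega,f)&=\frac1{|H^1(\tG,\mu)|}\sum_{db=\omega}\ \prod_v\frac1{|G|}
\sum_{\varphi_v}f_v(\varphi_v,\varphi_v^*b).
\end{align*}
The expectation is over the variable places and over independent markings of all listed
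places. In $Z_G$ we choose one $\theta$ for each $\varphi$. By reciprocity the choice does not
matter. The value of a standard weight on a global point does not depend on the marking.
In $B_G$ the sum is over $2$-cochains on $\tG$ modulo coboundaries, and it may be empty.

We may replace $\omega$ by $\omega+db$ and transport the weights along
$\theta\mapsto\theta+\varphi^*b$. This changes neither $Z_G$ nor $B_G$. When $\omega=0$, we
identify a weight with the function $\varphi\mapsto f(\varphi,0)$.

A quantity is \emph{negligible} if it is $O(q^{-\epsilon'n})$ for some $\epsilon'>0$. Constants
may depend on $K$, $G$, $\omega$, the bounds in the definition, and the parameters $\delta$ and
$\epsilon$, but not otherwise on the datum.

\section{Parameterizing lifts}\label{s3}

Let $M$ be a minimal normal subgroup of a solvable group $G$. It is an elementary abelian
$\ell$-group. Put $H=G/M$ and $M^*=\Hom(M,\mu)$. Choose coset representatives for $M$,
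including $1$, and write $g\in G$ as $a(g)\in M$ times its representative. Then $u=da$ is
inflated from $H$. Lifts to $G$ of a homomorphism $\psi$ to $H$ correspond to $M$-valued
$1$-cochains, again written $a$, with $da=\psi^*u$.

\subsection{Linear cochains}
Call a cochain on $\tG$ \emph{linear} if it has the form $x+a\cup y$, where $x$ and $y$ are
cochains on $\tH$ with values in $\mu$ and $M^*$. Linear cochains form a subcomplex.

We use the usual homotopy for conjugation. With $x'=g^{-1}xg$, put
\[
c^g(x_1,\dots,x_j)=g\,c(x_1',\dots,x_j'),\quad
h_gc(x_1,\dots,x_{j-1})=\sum_{i=0}^{j-1}(-1)^ic(x_1,\dots,x_i,g,x_{i+1}',\dots,x_{j-1}').
\]
Then $c^g-c=dh_gc+h_gdc$. If a $3$-cocycle $\omega$ vanishes on an abelian normal subgroup
$N$, then $h_g\omega|_N$ is a $2$-cocycle. Let $\Xi_\omega(g)$ be its alternating form. The
crossed homomorphism $\Xi_\omega$ factors through $\tG/N$, and it represents the component of
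$\omega$ in the term $H^1(\tG/N,H^2(N,\mu))$ of the Hochschild--Serre spectral sequence. If
$b|_N$ is a cocycle with alternating form $A$, then
\begin{equation}\label{Xi}
\Xi_{\omega+db}(g)=\Xi_\omega(g)+gA-A .
\end{equation}
We take $N=M$ unless we say otherwise. A linear $\omega$ vanishes on $M$ and has $\Xi_\omega=0$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item The inclusion of the linear cochains is bijective on $H^1$ and injective on $H^2$.
\item If $b$ is a $2$-cochain, $db$ is linear and $b|_M$ is a coboundary, then $b$ is linear up
to a coboundary.
\item If $\omega|_M=0$ and $\Xi_\omega=0$, then $\omega+db$ is linear for some $b$ whose
restriction to $M$ is a coboundary.
\end{enumerate}
\end{lemma}
\begin{proof}
The Hochschild--Serre filtration has $E_1^{i,j}=C^i(\tH,H^j(M,\mu))$, and the linear cochains
account exactly for the rows $j=0,1$. The quotient complex $Q$ therefore has $H^0(Q)=H^1(Q)=0$
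and $H^2(Q)=H^2(M,\mu)^{\tH}$. This gives (1) and (2). A class in $H^3(Q)$ that vanishes on $M$ is
determined by its component in $H^1(\tH,H^2(M,\mu))$. So in (3) some $\omega+db$ is linear. By
\eqref{Xi} the class of $b|_M$ is invariant, and we may remove it by subtracting a
representative of $H^2(Q)$.
\end{proof}

\subsection{Poisson summation}
For the rest of this section, $\omega=\omega_0+a\cup u'$ is a linear cocycle. A \emph{dual lift} of
$\psi$ is an $M^*$-valued $1$-cochain $\xi$ with $d\xi=\psi^*u'$. Equivalently, it is a lift of $\psi$ to
an extension of $\tH$ by $M^*$. We suppress $\psi^*$ from the notation. We have
\[\omega+d(a\cup\xi)=\omega_0+u\cup\xi=:\omega_\xi .\]
For local $\psi$ and $\xi$, and for $d\theta'=\omega_\xi$, define
\[
\hat f(\psi,\xi,\theta')=\frac1{|M|}\sum_{a\text{ lifting }\psi}f(a,\theta'-a\cup\xi).
\]
By local duality, the transform of the standard weight is standard. The group $M$ acts on
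local points by
\begin{equation}\label{action}
m\colon(a,\theta)\longmapsto(a+dm,\ \theta+m\cup u').
\end{equation}
Since $d(m\cup\xi)=dm\cup\xi+m\cup u'$, averaging $f$ over this action does not change $\hat f$.

\begin{lemma}\label{poisson}
Fix the places and their markings, and suppose that the weights are invariant under
\eqref{action}. For every surjective $\psi\colon\Gamma\to\tH$,
\[
\sum_a\prod_vf_v(a,\theta)=\sum_\xi\prod_v\hat f_v(\psi,\xi,\theta'),
\]
where the sums run over the global lifts and the global dual lifts of $\psi$.
\end{lemma}
\begin{proof}
The modules $M$ and $M^*$ are irreducible. A solvable group has trivial $H^1$ in a faithful
irreducible module, so locally trivial classes in $H^1(K,M)$ and $H^1(K,M^*)$ vanish. By
Poitou--Tate duality the same holds for $H^2$.

If $\psi$ has no lift at some place, both sides vanish. Suppose it has no dual lift at $v$. Local
duality gives $m\in H^0(K_v,M)$ with $\inv(m\cup u')\ne0$. Invariance then forces $f_v$ to vanish
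above $\psi$, and again both sides vanish.

We may therefore choose a global lift $a_0$, a global dual lift $\xi_0$, and $\theta_0'$ with
$d\theta_0'=\omega_{\xi_0}$. By invariance,
\[F_v(z)=f_v\big(a_0+z,\ \theta_0'-(a_0+z)\cup\xi_0\big)\]
is a function on $H^1(K_v,M)$. For $\xi=\xi_0+y$ take $\theta'=\theta_0'+a_0\cup y$. Then
\[\hat f_v(\psi,\xi,\theta')=\frac1{|H^0(K_v,M)|}\sum_{z\in H^1(K_v,M)}F_v(z)\,\ee(-\inv z\cup y)
=:\hat F_v(y).\]
The assertion is now the Poisson formula
\[\frac1{|H^0(K,M)|}\sum_{z\in H^1(K,M)}\prod_vF_v(z)
=\frac1{|H^0(K,M^*)|}\sum_{y\in H^1(K,M^*)}\prod_v\hat F_v(y).\]
It holds because the two global groups are exact annihilators of one another, and the
normalisation is the Greenberg--Wiles formula \cite[8.6.10, 8.7.9]{NSW}.
\end{proof}

A weight is \emph{free} if it is supported on homomorphisms with $\varphi(\iota)\in M\setminus\{0\}$
and $\hat f$ vanishes whenever $\xi$ is ramified.

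\begin{lemma}\label{free}
Let $M\subseteq N\subseteq G$ be a subgroup, and suppose that $\omega=db$ on $N\times\Pi_d$, with $b|_M$ a
coboundary. Let $f$ be supported on the set of $\varphi\colon T_d\to N$ for which $\varphi(\iota)$ lies in a
given subset of $M\setminus\{0\}$. If on this set $f(\varphi,\varphi^*b)$ depends only on
$\varphi\bmod M$, then $f$ is free.
\end{lemma}
\begin{proof}
Lemma \ref{linear} does not use the minimality of $M$, so we may assume that $b=b'-a\cup s$.
Adding an unramified cocycle $z$ to $a$ multiplies each term of $\hat f$ by
$\ee(-\inv z\cup(\xi-\psi^*s))$. Hence $\hat f=0$ unless $\xi-\psi^*s$ is unramified. The cochain
$\psi^*s$ is itself unramified.
\end{proof}

There are finitely many $s\in C^1(\tH,M^*)$ with $ds=u'$. Each gives a cocycle $\omega_s$ on $\tH$ and
weights $f_s(\psi,\theta')=\hat f(\psi,\psi^*s,\theta')$.

\begin{lemma}\label{Bdescent}
The terms of $B_G(\omega,f)$ for which $b|_M$ is a coboundary add up to
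$|M|^{-1}\sum_sB_H(\omega_s,f_s)$.
\end{lemma}
\begin{proof}
A pair $(s,b')$ with $db'=\omega_s$ gives $b=b'-a\cup s$ with $db=\omega$, and the local factors agree.
By Lemma \ref{linear}(2) we obtain exactly the stated $b$. By Lemma \ref{linear}(1), the fibres of
this map are cosets of the group of linear $2$-coboundaries modulo those from $\tH$. The linear
$1$-cochains are $C^1(\tH,\mu)\oplus M^*$, so this group has order
$|M|\,|H^1(\tH,\mu)|/|H^1(\tG,\mu)|$.
\end{proof}

\section{Counting torsion classes}\label{s4}

The notation of this section is independent of the rest of the paper.

\begin{proposition}\label{torsion}
Fix $K$, an integer $t$ and a prime $\ell\nmid q$. For tame Galois extensions $L/K$ of degree $t$ and
genus $g\to\infty$, we have $\log|\Pic^0(L)[\ell]|=o(g)$.
\end{proposition}

After a constant extension of bounded degree, we may assume that $K$ and $L$ have the same constant
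field $\FF_q$, that $q\ge9$, and that $\ell\mid q-1$. Let $Y$ be the curve of $Lk$, and fix a separating
element $x\in K$. Call a point of $Y$ \emph{bad} if it lies above a place of $K$ where $x$ has a pole or
$dx$ has a zero. There are $O(1)$ bad points.

Choose $0<\vartheta<1$ and $m\ge2$. Then take $w$ large in terms of these, and $g$ large in terms of all
three. Implied constants depend only on $K,t,\ell$ unless indicated.

\subsection{Functions attached to torsion classes}
For $a\in\Pic^0(L)[\ell]$, choose a divisor $D_a$ in that class and $f_a\in L$ with divisor $\ell D_a$. Let
$\Omega$ be the maximal unramified abelian extension of $Lk$ of exponent $\ell$. It contains
$f_a^{1/\ell}$. Extend each $\sigma\in\Gal(L/K)$ to a $k$-automorphism of $\Omega$.

The number of effective divisors of $L$ of degree $g-1$ is at most $|\Pic^0(L)|/(\sqrt q-1)^2$
\cite[Lemma 3]{NX}. By averaging, there is a divisor $D_0$ of degree $g-1$ with $h^0(D_0+D_a)=0$ for at
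least half of the classes $a$. We keep only these. By Riemann--Roch, choose $D\sim D_0+(x)_\infty$ whose
support avoids the bad points and whose positive and negative parts have degree $O(g)$. Put
\[V_a=H^0(D+D_a)\,f_a^{1/\ell}.\]
Elements of $V_a$ have divisor at least $-D$. The bundle $x_*\mathcal O(D_0+D_a)$ on $\mathbb P^1$ has no
cohomology, so it is a sum of copies of $\mathcal O(-1)$. It follows that
\begin{equation}\label{span}
V_a\text{ spans }Lf_a^{1/\ell}\text{ over }K.
\end{equation}
Choose $0\neq s_a\in V_a$. The element $s_a^\ell\in L$ determines $a$.

Call a point \emph{special} if it is not bad and either ramifies over $K$ or lies in the support of a
conjugate of $D$. There are $O(g)$ special points. Let $y$ be one of them, with ramification index $e_y$,
and put $z=x-x(y)$. The completed stalk of the direct image of $\mathcal O(D)$ below $y$ has a
$k[[z]]$-basis consisting of $e_y$ consecutive powers of $z^{1/e_y}$ at each conjugate of $y$. Its image
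under $h\mapsto(\sigma h)_\sigma$ is therefore
\[\mathcal L_y=T_y\operatorname{diag}(z^{\alpha_1},\dots,z^{\alpha_t})\,k[[z]]^t,\qquad
T_y\in\mathrm{GL}_t(k),\quad\alpha_i\in e_y^{-1}\ZZ .\]
A conjugate of $y$ with coefficient $\nu$ in $D$ contributes $(e_y-1)/2-\nu$ to $\sum_i\alpha_i$. Let
$\bar\alpha_y$ be the mean of the $\alpha_i$. Since $\deg D=g+O(1)$, the Riemann--Hurwitz formula gives
\begin{equation}\label{alpha}
\sum_{y\text{ special}}e_y\bar\alpha_y=O(1),\qquad
\sum_{y\text{ special}}e_y\big(1+\max_i|\alpha_i|\big)=O(g).
\end{equation}
The function $f_a$ is an $\ell$-th power in every completion of $Lk$. Thus at each point of $\Omega$ above
$y$ there is $\zeta\in\mu_\ell^{\,t}$ such that $(\sigma s)_\sigma\in\zeta\mathcal L_y$ for all $s\in k[x]V_a$.

Put $\rho=\lfloor\vartheta g/m^2\rfloor$. There are exponentially many irreducible polynomials of degree
$\rho$, while each $s_a^\ell$ has $O(g)$ zeros. So we can choose such a polynomial $R\in\FF_q[x]$ with no bad or
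special zeros, for which at least half of the $s_a^\ell$ are units at all zeros of $R$. By the pigeonhole
principle, there is a set $\mathcal S$ of such classes on which $s_a^\ell\bmod R^{m^2+m}$ is constant, with
\begin{equation}\label{cluster}
\log|\Pic^0(L)[\ell]|\le\log|\mathcal S|+O(\vartheta g).
\end{equation}

Let $\partial_j$ be the Hasse derivatives with respect to $x$, and put
$J(s)=(\partial_j\sigma s)_{0\le j<m,\,\sigma}\in\Omega^{tm}$. The group $\mu_\ell^{\,t}$ acts on such vectors by
scaling the coordinates with a given $\sigma$. At each zero $y$ of $R$ there is an integral local vector $J_y$
such that, for every $a\in\mathcal S$ and every point above $y$,
\begin{equation}\label{close}
J(s_a)\equiv\zeta J_y\pmod{z^{m^2}}\qquad\text{for some }\zeta\in\mu_\ell^{\,t},
\end{equation}
where again $z=x-x(y)$.

\subsection{An auxiliary polynomial}
Give the variable $X_{j,\sigma}$ weight $j+1$. Let $\mathcal M$ be the set of exponents $\lambda$ of monomials of
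weight at most $w$, and put $\kappa=w/(tm)$. Write $|\lambda|_\sigma=\sum_j\lambda_{j,\sigma}$ and
$|\lambda|=\sum_\sigma|\lambda|_\sigma$.

As $w\to\infty$, the vectors $((j+1)\lambda_{j,\sigma}/w)$ equidistribute in the standard simplex of dimension
$tm$. On that simplex, one minus the sum of the coordinates has mean less than $1/(tm)$. Each coordinate
has density at most $tm$. A linear form with coefficients $c_i$ has variance at most $\sum c_i^2/(tm)^2$.
Since $\sum(j+1)^{-2}$ converges, there is an integer $d\ll\kappa\log m$ such that, on average over $\mathcal M$,
\begin{equation}\label{means}
\EE(w-\wt\lambda)\ll\kappa,\qquad\EE\Big||\lambda|_\sigma-\frac dt\Big|\ll\kappa,\qquad
\EE\sum_{(j+1)\lambda_{j,\sigma}<\vartheta\kappa}\frac1{j+1}\ll\vartheta\log m .
\end{equation}
By Markov's inequality and the pigeonhole principle, there is $\mathcal T\subseteq\mathcal M$ with
$|\mathcal T|\gg|\mathcal M|$ on which every $|\lambda|_\sigma$ is constant modulo $\ell$ and
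\begin{equation}\label{typical}
|\lambda|=d+O(\kappa),\qquad\sum_{(j+1)\lambda_{j,\sigma}<\vartheta\kappa}\frac1{j+1}\ll\vartheta\log m .
\end{equation}

\begin{lemma}\label{aux}
There is a non-zero $Q=\sum_{\lambda\in\mathcal T}c_\lambda X^\lambda$, with $c_\lambda\in Lk$, that has multiplicity at
least $d-O(\kappa/\vartheta)$ at $J(s_a)$ for every $a\in\mathcal S$.
\end{lemma}
\begin{proof}
Choose a large constant $C_1$, then a larger constant $C_2$, and put $\Delta=\lceil C_2\kappa g\rceil$. We take each
$c_\lambda$ in $H^0(Y,\mathcal O(E))$, where
\[
E=\sum_{y\text{ special}}\lfloor e_y(\bar\alpha_yd-C_1\kappa)\rfloor\,y+m^2d\,(R)_0-(m^2\rho d-\Delta)(x)_\infty .
\]
By \eqref{alpha} and Riemann--Roch, this gives a space of polynomials of dimension at least
$|\mathcal T|\Delta/2$. We impose two kinds of linear conditions.

\emph{At a special point $y$, we require $Q$ to be integral on the jets of $\mathcal L_y$.} Let $U_{j,i}$ be the
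linear form in $X$ that computes $\partial_j(z^{-\alpha_i}(T_y^{-1}\mathbf s)_i)$ from the jet of a vector $\mathbf s$.
It is integral on the jets of $\mathcal L_y$. By the Leibniz rule, the forms $z^{j+\alpha_i}U_{j,i}$ are obtained from
the forms $z^jX_{j,\sigma}$ by an invertible substitution over $k$ that is triangular in $j$. This substitution
preserves the polynomials of weight at most $w$.

For $\lambda\in\mathcal T$ we have $\sum j\lambda_{j,\sigma}\le w-d+C_1\kappa$. So, as a polynomial in either set of forms,
$Q$ has coefficients of $z$-order at least $-(w-d+\bar\alpha_yd)$. The coefficient of $U^\nu$ in $Q$ therefore has a
pole of $z$-order at most
\[
(w-d+\bar\alpha_yd)-\sum_{j,i}(j+\alpha_i)\nu_{j,i}
=(w-\wt\nu)+\sum_i(\alpha_i-1)\Big(\frac dt-|\nu|_i\Big).
\]
We require all these coefficients to be integral. By \eqref{means} and \eqref{alpha}, this amounts to
$O(\kappa g|\mathcal M|)$ conditions in total.

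\emph{At a zero $y$ of $R$, we require $Q(J_y+z^{m^2}U)$ to have integral coefficients.} The coefficient of $U^\nu$
has a pole of order at most $m^2(d-|\nu|)$. There are $O(\rho)$ such points, so this again amounts to
$O(\kappa g|\mathcal M|)$ conditions.

For $C_2$ large there is a non-zero solution $Q$. By the choice of $\mathcal T$, the group $\mu_\ell^{\,t}$ acts on $Q$
through a character, so both conditions also hold after scaling by any $\zeta$.

Fix $a\in\mathcal S$. Let $b_i$ run over the products $R^{m^2+m}x^js$, with $0\le j<m$ and $s$ in a basis of $V_a$. By
\eqref{span}, the vectors $(\sigma s)_\sigma$ span $\Omega^t$. By the Leibniz rule, the $J(b_i)$ therefore span $\Omega^{tm}$.
Expand
\[Q\Big(J(s_a)+\sum_iT_iJ(b_i)\Big)=\sum_\nu Q_\nu T^\nu,\qquad Q_\nu\in\Omega .\]
Our conditions and \eqref{close} show that $Q_\nu$ is regular away from the bad points. At a bad point,
$\partial_j$ lowers valuations by $O_m(1)$, since only finitely many local fields occur. Up to an error $O_{m,w}(1)$
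at each bad point, the divisor of $Q_\nu$ is thus at least
\[\big(m^2\rho d-\Delta-|\nu|(m^2+m)\rho\big)(x)_\infty .\]
A non-zero function has a divisor of degree zero. Hence $Q_\nu=0$ whenever
$|\nu|(m^2+m)\rho<m^2\rho d-2\Delta$. Since $d/m\ll\kappa$ and $\Delta/(m^2\rho)\ll\kappa/\vartheta$, the lemma follows.
\end{proof}

\subsection{The zero estimate}
\begin{lemma}\label{zero}
Let $0\ne Q\in k[X_1,\dots,X_r]$ have leading monomial $X^\lambda$ for the lexicographic order with $X_r$ largest.
There are functions $\pi_i\colon k^{i-1}\to k$ such that, for all $z\in k^r$,
\[\sum_{i:\ z_i\ne\pi_i(z_1,\dots,z_{i-1})}\lambda_i\le2\big(|\lambda|-\operatorname{mult}_zQ\big).\]
\end{lemma}
\begin{proof}
Put $Q_r=Q$, and let $Q_{i-1}$ be the leading coefficient of $Q_i$ in $X_i$. Let $m_i$ be the multiplicity of $Q_i$
at $(z_1,\dots,z_i)$, so that $m_0=0$. Choose, in terms of $z_1,\dots,z_{i-1}$ alone, a Hasse derivative $\partial$ of order
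$m_{i-1}$ such that $\partial Q_{i-1}$ does not vanish there. Then $\partial Q_i(z_1,\dots,z_{i-1},X_i)$ has degree $\lambda_i$ and
vanishes at $z_i$ to order at least $m_i-m_{i-1}$. It has at most one root of multiplicity greater than $\lambda_i/2$. Let
$\pi_i$ be that root if it exists, and $0$ otherwise. Then $m_i-m_{i-1}\le\lambda_i$ always, and
$m_i-m_{i-1}\le\lambda_i/2$ when $z_i\ne\pi_i$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torsion}]
Choose $m$ distinct places of $L$, neither bad nor special, of degree $\lceil Cg/m\rceil$, where $C$ is a large
constant. Choose a point of $\Omega$ above each. Let $a$ be uniform in $\mathcal S$. Let $h(j)$ be the Shannon entropy of
the values of $(\partial_i\sigma s_a)_{i<j,\,\sigma}$ at one of these points, averaged over the $m$ points.

The functions $s_a^\ell$ have poles bounded by $\ell D$. So for $1\le j\le m$, these values at any $\lceil m/j\rceil$ of the
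points determine $a$. Subadditivity of entropy gives $h(j)\ge j\log|\mathcal S|/(2m)$. By partial summation,
\begin{equation}\label{lower}
\sum_{j=0}^{m-1}\frac{h(j+1)-h(j)}{j+1}\ge\frac{\log m}{2m}\log|\mathcal S| .
\end{equation}

At each of the points, scale $Q$ so that it has a non-zero reduction. Multiplicities do not decrease on reduction.
Apply Lemma \ref{zero}, with the variables listed by increasing $j$. The leading exponent $\lambda$ lies in $\mathcal T$. Let
$I(a)$ be the set of indices $(j,\sigma)$ at which the value of $J(s_a)$ differs from its prediction. By Lemma \ref{aux}
and \eqref{typical},
\[\sum_{I(a)}\lambda_{j,\sigma}\ll\frac\kappa\vartheta,\qquad\text{and hence}\qquad
\sum_{I(a)}\frac1{j+1}\ll\vartheta\log m+\vartheta^{-2}.\]
All the values lie in the extension of degree $\ell$ of the residue field. So the entropy of a coordinate, given the
earlier ones, is at most $\log2+O(g/m)\Pr[(j,\sigma)\in I(a)]$. The left side of \eqref{lower} is therefore
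$O\big(\log m+(g/m)(\vartheta\log m+\vartheta^{-2})\big)$. With \eqref{cluster} this gives
\[\log|\Pic^0(L)[\ell]|\ll m+g\Big(\vartheta+\frac1{\vartheta^2\log m}\Big).\]
Take $\vartheta$ small, and then $m$ large.
\end{proof}

\section{Analytic lemmas}\label{s5}

A set $S$ of places of total degree $O(n)$ has $O(n/\log n)$ elements. A product of bounded weights over $S$ is therefore
at most $q^{o(n)}$.

\begin{lemma}\label{few}
For solvable $G$, at most $q^{o(n)}$ homomorphisms $\Gamma\to G$ are unramified outside $S$. The same bound holds for pairs
consisting of a homomorphism and a dual lift.
\end{lemma}
\begin{proof}
We lift through one chief factor $M$ at a time. The lifts, if any exist, form a torsor under the $M$-valued cocycles
unramified outside $S$. The module $M$ is split by a tame Galois extension $L$ of bounded degree and genus $O(n)$. By class
field theory there are at most $O(1)^{|S|+1}|\Pic^0(L)[\ell]|^{O(1)}$ such cocycles. Apply Proposition \ref{torsion}.
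\end{proof}

We use Weil's Riemann hypothesis in the following form \cite{MS}. Let $\Gamma$ surject onto an extension of $\Pi$ by a group of
bounded order, tamely and with no ramification outside $S$. Then the Frobenius element of a random marked place of degree
$d\ll n$ outside $S$ is equidistributed in its fibre over $\Pi$, with error $O(n^2q^{-d/2})$.

A \emph{block} is a set of variable places whose degrees $d$ satisfy $q^d\ge n^{16}$ and add up to at least $\epsilon n$. A datum
is \emph{generating} for $H$ if the conditions on inertia imposed by its weights force a homomorphism $\Gamma\to\tH$ to be
surjective.

\begin{lemma}\label{descent}
Let $G,M,H$ be as in Section \ref{s3}, with $\omega$ linear. Suppose that the datum is generating for $H$ and contains a block
whose weights are free and depend only on the degree. Then
\[Z_G(\omega,f)-\frac1{|M|}\sum_sZ_H(\omega_s,f_s)\]
is negligible.
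\end{lemma}
\begin{proof}
Fix $\psi$ and the places. Let $\Gamma_\psi$ be the kernel of $\Gamma\to\tH$. A lift $a$ that contributes is non-zero on $\Gamma_\psi$,
because of its ramification in the block. By irreducibility it maps $\Gamma_\psi$ onto $M$. Conjugating a marking by
$\gamma\in\Gamma_\psi$ replaces $(a,\theta)$ by $(a^\gamma,\theta+h_\gamma\omega)$, which is the action \eqref{action} of $a(\gamma)$. So we may
average every weight over $M$, and then apply Lemma \ref{poisson}.

By freeness, only pairs $(\psi,\xi)$ unramified in the block contribute. Given the other places, there are at most $q^{o(n)}$ such
pairs. Those with $\xi|_{\Gamma_\psi}=0$ are the pairs $(\psi,\psi^*s)$, and they give the stated sum.

For any other pair, $\xi(\Gamma_\psi)=M^*$. At a place $P$ of the block, $\hat f$ is the standard weight times a bounded function $x(P)$
of $(\psi(F),\xi(F))$. Adding an unramified cocycle $y$ to $\xi$ multiplies each term of $\hat f$ by $\ee(-\inv z\cup y)$, where $z$ is the
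difference between $a$ and an unramified lift. As $z$ is ramified, this is a non-trivial character of $y(F)\in M^*$. By Weil's theorem,
$x(P)$ has mean $O(n^2q^{-d/2})$ over the marked places of degree $d$.

Suppose the block has $j$ places of degree $d$. Express the sum over distinct $j$-tuples in terms of power sums, and bound the higher
power sums trivially. The mean of $x(P_1)\cdots x(P_j)$ is then at most $j!\,O(n^2q^{-d/2})^j\le q^{-jd/4}$. So the pair contributes at most
$q^{-\epsilon n/4+o(n)}$.
\end{proof}

Put $G^{(1)}=G\times_HG$, with projections $p_0,p_1$, and let $\omega^{(1)}=p_1^*\omega-p_0^*\omega$. Two weights $f_0,f_1$ for $\omega$ give a weight
$\overline{f_0}\otimes f_1$ for $\omega^{(1)}$.

\begin{lemma}\label{CS}
Let $P$ be a variable place of degree at least $\epsilon n$ whose weight forces $\varphi(\iota)\in M$. Define a datum for $G^{(1)}$ as follows.
Replace $P$ by two variable places $P,P'$ of the same degree, with weights $\overline{\rm standard}\otimes f_P$ and
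$\overline{f_P}\otimes{\rm standard}$. Use $\overline{f_v}\otimes f_v$ at all other places. If $Z_{G^{(1)}}$ is negligible, then so is $Z_G$.

Let $P^*$ be another listed place, whose weight is supported on a set $\mathcal F$ of homomorphisms. The conclusion still holds if at $P^*$ we use
the weight that is supported on $\{(\varphi,\varphi):\varphi\in\mathcal F\}$ and equals $1$ there for $\theta=0$.
\end{lemma}
\begin{proof}
Apply the Cauchy--Schwarz inequality, with the marked place $P$ and the lift of $\psi$ inside, and with $\psi$ and all other marked places outside.
Since $\psi$ is unramified at $P$, Lemma \ref{few} shows that this loses a factor $q^{o(n)}$. Expand the square. The terms with $P=P'$ are negligible.

For the variant, also put $\varphi|_{P^*}$ outside. The absolute value of $f_{P^*}$ is then constant in each inner sum, and we bound it by a constant
on $\mathcal F$ before expanding.
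\end{proof}

\begin{lemma}\label{perm}
Let $u_i$ be the number of $i$-cycles of a uniformly random permutation of $N$ letters, and let $A\ge1$. If $0\le\lambda_i\le A$, then
\[\EE\prod_i\lambda_i^{u_i}\le eA\exp\Big(\sum_{i\le N}\frac{\lambda_i-1}i\Big).\]
The probability that the cycles of length at most $y$ cover at least $N/2$ letters is at most $e^{A+1}A^{1-N/(2y)}$.
\end{lemma}
\begin{proof}
The expectations $b_N$ have generating function $\exp(\sum\lambda_iT^i/i)$. Hence
$Nb_N=\sum_i\lambda_ib_{N-i}\le A\exp(\sum_{i\le N}\lambda_i/i)$, which gives the first claim. For the second, take $\lambda_i=A^{i/y}$ for $i\le y$ and
$\lambda_i=1$ otherwise, and use Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

\subsection{Averaging over large split places}
Let $1\ne g\in G$. A \emph{$g$-place} is a variable place whose degree is at least $\epsilon n$ and divisible by an integer $d_0$, and whose weight is supported
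on the $\varphi$ with $\varphi(\iota)=g$ and $\varphi(F)\in\langle g\rangle$.

\begin{proposition}\label{key}
Let $G$ be solvable and $\omega\in Z^3(\tG,\mu)$. There is $d_0=d_0(G,\omega,q)$ with the following property. If a datum has at least three $g$-places for every
$g\ne1$, then $Z_G(\omega,f)-B_G(\omega,f)$ is negligible.
\end{proposition}
\begin{proof}
We use induction on $|G|$. For $G=1$ the two quantities are equal. Otherwise, let $M$ be a minimal normal subgroup. Only finitely many cochains on groups of the
form $\tG$ occur in the induction. We take $d_0$ so divisible that they all factor through $\Pi/\Pi_{d_0}$ and have values fixed by $\Pi_{d_0}$, and so that
$q^{d_0}\equiv1\bmod|G|^2$.

The datum is generating for $H$. Lemma \ref{CS} will be applied only at $m$-places with $m\in M$. By irreducibility, the resulting data are generating for the
quotient by the diagonal copy of $M$.

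The group $H_3(M,\ZZ)$ is generated by the images of cyclic subgroups and by triple products of elements of $M$. The following three cases are therefore exhaustive.
In the first two, $\omega$ is not a coboundary, so $B_G=0$.

\smallskip
\emph{Case 1: the class of $\omega$ is non-zero on some $\langle m\rangle\subseteq M$.} Identify $\langle m\rangle$ with $\ZZ/\ell$. On it we may assume that $\omega=x\cup c$,
where $x$ is a non-trivial character and $c$ is the carry cocycle. At an $m$-place, $\varphi$ lifts to $\tilde\varphi\colon T_d\to\ZZ/\ell^2$. With square brackets denoting least
residues, we can take
\[\theta=-\varphi^*x\cup\frac{[\varphi]-\tilde\varphi}\ell .\]
The change of marking $F\mapsto\iota^\ell F$ fixes $\varphi$ and alters the second factor by a non-zero unramified character. It thus adds to $\theta$ a class with non-zero invariant.
Averaging over the markings gives $Z_G=0$.

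\smallskip
\emph{Case 2: $\omega$ is non-zero on a triple product $m_1m_2m_3$.} Let $P_1,P_2,P_3$ be $m$-places for some $0\ne m\in M$. Apply Lemma \ref{CS} at $P_1$, and then again at $P_2$ with the
diagonal copy of $M$. Use the variant at $P_3$ both times, with $\mathcal F$ the set of $\varphi\colon T_d\to M$ such that $\varphi(\iota)=m$. We obtain the group
$G^{(2)}=M^2\rtimes G$ and the cocycle
\[\omega^{(2)}=\sum_{i,j\in\{0,1\}}(-1)^{i+j}p_{ij}^*\omega,\qquad p_{ij}(x,y,g)=x^iy^jg .\]
It vanishes on the two subgroups $x=1$ and $y=1$. These contain $M\subseteq G$ and generate the group, so $\Xi_{\omega^{(2)}}=0$. By Lemma \ref{linear}(3) we can make $\omega^{(2)}$ linear. The
weight at $P_3$ is then free by Lemma \ref{free}, and Lemma \ref{descent} applies.

If some $s$ existed, $\omega^{(2)}$ would be cohomologous to a cocycle inflated from $(G^{(2)}/M)\times\Pi$. This is impossible, since it is non-zero on the triple product of
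$(m_1,1,1)$, $(1,m_2,1)$ and $(1,1,m_3)$. So $Z_{G^{(2)}}$ is negligible, and hence so is $Z_G$.

\smallskip
\emph{Case 3: $\omega|_M$ is a coboundary.} We may assume that $\omega|_M=0$. At an $m$-place with $m\in M$, the value $f(\varphi,0)$ is a function of $\varphi(F)\in M$. We expand it in characters
$\ee\circ\eta$ with $\eta\in M^*$. The change of marking $F\mapsto\iota F$ shows that only those with $\eta(m)=0$ contribute to $Z_G$.

Fix an $m_1$-place $P_1$ with $m_1\in M$. By linearity, assume that its weight is given by one character $\eta_1$. Consider the following condition:
\begin{equation}\label{star}
\text{there is an alternating form $\beta$ on $M$ with }\ \Xi_\omega(g)=\beta-g\beta\ \text{ and }\ \eta_1=\beta(\cdot,m_1).
\end{equation}

\emph{Suppose that \eqref{star} holds.} Choose a $2$-cochain whose restriction to $M$ is a cocycle with form $\beta$, and add its coboundary to $\omega$. By \eqref{Xi} and Lemma \ref{local}(1), we now have
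$\Xi_\omega=0$ and $\eta_1=0$. By Lemma \ref{linear}(3) we may also assume that $\omega$ is linear. The weight at $P_1$ is then free, so Lemma \ref{descent} applies.

If $db=\omega$, the form $A$ of $b|_M$ is invariant. If $A\ne0$, irreducibility gives $A(\cdot,m_1)\ne0$, and the local factor of $B_G$ at $P_1$ vanishes. So Lemma \ref{Bdescent} accounts for all of $B_G$.
For $g\notin M$, a $g$-place becomes a $gM$-place for each $f_s$. The induction hypothesis gives the result.

\emph{Suppose that \eqref{star} fails.} If $db=\omega$ and the local factor at $P_1$ is non-zero, then the negative of the form of $b|_M$ satisfies \eqref{star}. Hence $B_G=0$. We must show that $Z_G$ is
negligible.

Let $P_2\ne P_1$ be an $m_2$-place with $0\ne m_2\in M$, and consider a character $\eta_2$ in its weight with $\eta_2(m_2)=0$. Apply Lemma \ref{CS} at $P_1$. On the diagonal copy of $M$ we have
$\Xi_{\omega^{(1)}}(g_0,g_1)=\Xi_\omega(g_1)-\Xi_\omega(g_0)=0$, so we can make $\omega^{(1)}$ linear. Put $N=M\times M$. The original $\omega^{(1)}$ vanishes on $N$, and the weight at $P_2$ takes the value
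$\ee(\eta_2(\varphi_1(F)-\varphi_0(F)))$ at $\theta=0$. It is therefore free by Lemma \ref{free}. Apply Lemma \ref{descent}.

Each resulting $s$ gives a $2$-cochain $b$ for which $\omega^{(1)}+db$ is inflated from the quotient by the diagonal. Since $N\to N/M$ splits, we can alter $b$ by an inflated cochain so that $b|_N$ is a cocycle.
Let $A$ be its alternating form, and define the bilinear form
\[\beta(x,y)=A\big((x,x),(0,y)\big).\]
Apply \eqref{Xi} to $N$ and the element $(g,g)$, and evaluate at $((x,x),(0,y))$. Inflated forms vanish on this pair, so
\begin{equation}\label{b1}
\Xi_\omega(g)=\beta-g\beta .
\end{equation}

Now compute the weights $f_s$ by Lemma \ref{local}(1). At $P_1$ the inertia generator maps to $(0,m_1)$, and $f_s$ is a sum over diagonal translates of $\varphi(F)$. It vanishes unless
\begin{equation}\label{b2}
\eta_1=\beta(\cdot,m_1).
\end{equation}
At $P_2$ the inertia generator maps to $(m_2,m_2)$. There $f_s$ is supported on unramified homomorphisms with Frobenius $y\in N/M\cong M$, and is proportional to $\ee(\eta_2(y)+\beta(m_2,y))$. By Weil's theorem and
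Lemma \ref{few}, the term $s$ is negligible unless this character is trivial. In that case
\begin{equation}\label{b3}
\beta(m_2,m_2)=0 .
\end{equation}

At most one bilinear form satisfies \eqref{b1} and \eqref{b2}, because the difference of two is invariant and has $m_1$ in its right kernel. As \eqref{star} fails, that form, if it exists, is not alternating. We can
therefore choose $m_2$ so that no form satisfies all of \eqref{b1}--\eqref{b3}. With this choice every term is negligible.
\end{proof}

\subsection{An upper bound}
From now on $\omega=0$ and the weights are non-negative. The \emph{mass} of a weight is $\mathfrak m(f)=|G|^{-1}\sum_\varphi f(\varphi)$.

\begin{lemma}\label{upper}
Let $G$ be solvable. Suppose that for each type $c$ the datum contains a block whose weights are supported on type $c$. Let $u$ be the total number of places in these blocks. Then, up to a negligible error,
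\[Z_G(0,f)\le C^{u+1}\prod_{v\text{ outside the blocks}}\mathfrak m(f_v),\]
where $C$ depends only on $G$, $q$ and the bound on the weights.
\end{lemma}
\begin{proof}
We use induction on $|G|$, the case $G=1$ being clear. Choose a type contained in a minimal normal subgroup $M$. On its block, bound the weights by a constant times the indicator function of
$\varphi(\iota)\in M\setminus\{0\}$. This weight is free by Lemma \ref{free}. The datum is generating for $H$, since all types occur.

Lemma \ref{descent} leaves a bounded number of terms. In each, $|f_s(\psi,\theta')|\le|M|^{-1}\sum_af(a)$. The right side is an untwisted weight for $H$ with the same mass as $f$. The remaining blocks cover all types of $H$,
so the induction hypothesis applies.
\end{proof}

\subsection{Completion of the proof}
Let $\nn\in\Lambda$ with $\min n_c\ge\delta n$, and fix a small $\epsilon>0$. Let $S_0$ be the set of places where $\Sigma_v$ is not everything. At each of these, fix the type or require that there be no ramification, and take the corresponding
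indicator function as the weight. There are finitely many such choices.

The other ramified places of type $c$ have degrees $r_ci$, where $i$ runs over the parts of a partition of some $N_c=n_c/r_c+O(1)$. Given these partitions, we treat the places as variable, with the indicator function of type $c$ as weight. This
weight has mass $r_c$.

Call a place \emph{long} if its degree is at least $\epsilon n$ and divisible by $d_0$. At a long place we split the weight into the indicator functions of $\{\varphi(\iota)=g,\ \varphi(F)\in\langle g\rangle\}$, for $g$ of type $c$, and a remainder. A \emph{pattern}
consists of the partitions and a choice of one summand at each long place. Then
\[\frac{N(\nn)}{|G|}=\sum W\cdot Z_G(0,f),\]
summed over patterns and the choices at $S_0$, where $W$ is the number of ways to choose the sets of variable places of each type.

Give the patterns a probability measure $\mathbb P$ as follows. The partitions are the cycle types of independent random permutations of $N_c$ letters. At each long place, a summand is chosen with probability proportional to its mass. There are at most
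$(q^d/d)(1+O(q^{-d/2}))$ places of degree $d$. Hence
\begin{equation}\label{W}
W\prod_v\mathfrak m(f_v)\ll q^n\,\mathbb P(\text{pattern})\,\Theta,\qquad\Theta=\prod_{\text{parts }i}\big(1+Cq^{-i/2}\big).
\end{equation}
By Lemma \ref{perm}, each moment of $\Theta$ is bounded. There are at most $1/\epsilon$ long places, so $\sum W\ll_\epsilon q^n$. Negligible errors therefore contribute $o(q^n)$ in total.

Call a pattern \emph{good} if it has at least three $g$-places for every $g\ne1$. For good patterns, Proposition \ref{key} lets us replace $Z_G$ by $B_G$. Applying Lemma \ref{perm} to $2^{-\#\{g\text{-places}\}}$ shows that the other patterns have probability
$O(\epsilon^{a})$, for some $a>0$ independent of $\epsilon$. Since $|B_G|\ll\prod_v\mathfrak m(f_v)$, they contribute $O(\epsilon^{a/2}q^n)$ to $\sum WB_G$.

To bound their contribution to $\sum WZ_G$, select for each $c$ the largest parts until these add up to at least $N_c/2$. If more than $j$ parts are needed, then the parts of size at most $N_c/(2j)$ add up to at least $N_c/2$. By Lemma \ref{perm} this has
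probability $O_A(A^{-j})$ for every $A$. So if $u$ is the total number of selected parts, each moment of $C^u$ is bounded.

If a selected part has size $O(\log n)$, then parts of size $O(\log n)$ add up to at least $N_c/2$. Lemma \ref{perm}, with $A=\sqrt n$, shows that this has negligible probability. By Lemma \ref{few}, such patterns contribute $o(q^n)$. For all other patterns the
selected places form blocks. Lemma \ref{upper}, \eqref{W} and H\"older's inequality bound the contribution of those that are not good by $O(\epsilon^{a/3}q^n)+o(q^n)$. Letting $\epsilon\to0$, we obtain
\[\frac{N(\nn)}{|G|}=\sum W\cdot B_G(0,f)+o(q^n).\]

Now recombine the summands at the long places. The sum defining $B_G$ runs over $\alpha\in H^2(\tG,\mu)$. If $\alpha\notin\mathcal B$, then $[\cdot,g]_\alpha$ is non-trivial on the centraliser of some $g$, and likewise for every element of the same type. By Lemma
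\ref{local}(1), the local factor at a variable place of that type vanishes. If $\alpha\in\mathcal B$, the product of the local phases is $1$, by Lemma \ref{local}(2) and \eqref{Lambda}. With Lemma \ref{local}(3) we find that
\[N(\nn)=|G|\cdot|B_0(G)[q-1]|\cdot A(\nn)+o(q^n),\]
where
\[\sum_\nn A(\nn)\prod_cT_c^{n_c}=\prod_v\frac1{|G|}\sum_{\varphi\in\Sigma_v}T_{\mathrm{type}(\varphi)}^{\deg v}\]
and $T_{\mathrm{type}(\varphi)}=1$ for unramified $\varphi$.

For $v\notin S_0$ the Euler factor is $1+\sum_{r_c\mid\deg v}r_cT_c^{\deg v}$. The product therefore equals $\prod_c\zeta_{K_c}(T_c^{r_c})$ times a power series in the $T_c^{r_c}$ that converges absolutely for $|T_c|<q^{-1/2}$. Here $\zeta_{K_c}$ is the zeta
function of $K_c$. By Riemann--Roch, its $j$th coefficient is asymptotic to $h_cq^{r_c(j+1-g_K)}/(q^{r_c}-1)$. Dominated convergence gives $A(\nn)\sim\tau q^n$. This proves Theorem \ref{main}.\qed

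\section{The leading constant}\label{s7}

Let $\mathcal B_{\rm nr}\subseteq\mathcal B$ be the common kernel of the $\zeta_c$. By Lemma \ref{local}, it consists of the Brauer classes of $BG$ over $\FF_q$ that vanish at every local point. The index of $\Lambda$ in $\bigoplus_cr_c\ZZ$ is
$|\mathcal B/\mathcal B_{\rm nr}|$. Averaged over the residue classes of $\bigoplus_cr_c\ZZ$ modulo $\Lambda$, the limit of $N(\nn)/q^n$ is therefore
\[|G|\cdot\frac1{|\Hom(G,K^\times)|}\cdot|\mathcal B_{\rm nr}|\cdot\tau .\]
The first factor converts a groupoid count into a count of homomorphisms. The other three are the effective cone constant, the Brauer factor and the Tamagawa number of \cite{LS1}, in the multi-height form proposed in \cite[\S7]{HZ}. The Brauer--Manin
obstruction affects only the degrees of the invariants. In particular, conditions at different places are asymptotically independent.

For example, take $G=D_4=\langle r,s\rangle$ and $q$ odd. There are four types, each of length one, and $B_0(G)=0$. The subgroup $\Lambda$ is given by $n_r\equiv n_s\equiv n_{rs}\pmod2$. With no local conditions, the averaged constant is
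\[8\cdot\frac14\cdot\Big(\frac{h_Kq^{1-g_K}}{q-1}\Big)^4\prod_v\Big(1-\frac1{q_v}\Big)^4\Big(1+\frac4{q_v}\Big).\]
This is the function field counterpart of the constant found by Hansen and Zanoli.

\end{document}
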